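\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\bG{\mathbf G}
\def\bP{\mathbf P}
\def\HH{\mathfrak H}
\def\cD{\mathcal D}
\def\cA{\mathcal A}

\begin{document}

\title[K\"ahler lattices and compact subvarieties]{K\"ahler lattices and compact subvarieties of Hermitian locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lattice in a Lie group of Hermitian type is a K\"ahler group if and only if the boundary of its minimal compactification has codimension at least three. In particular $\Sp(4,\Z)$ is not K\"ahler, which settles the case left open by Toledo in 1990. We also find the maximal dimension of a compact Hodge generic subvariety of any non-compact Shimura variety with $\Q$-simple group.
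\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
A group is \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold. Let $G$ be a connected linear semisimple Lie group without compact factors whose symmetric space $D$ is Hermitian, and let $\Gamma\subset G$ be a lattice. The quotient $S=\Gamma\backslash D$ has a minimal compactification $S^*$, which is a normal projective variety. It is constructed in \cite{BB} for arithmetic lattices and in \cite{SY,Mok} for ball quotients. The general case reduces to these two by the arithmeticity theorem \cite{Margulis}. Set
\[
c(\Gamma)=\operatorname{codim}(S^*\setminus S,\,S^*),
\]
with $c(\Gamma)=\infty$ when $S$ is compact. This number does not change under passage to a subgroup of finite index.

\begin{THM}\label{THM:A}
The lattice $\Gamma$ is a K\"ahler group if and only if $c(\Gamma)\ge 3$. In particular, no group commensurable with $\Sp(4,\Z)$ is K\"ahler, and a non-uniform lattice in $\Sp(4,\R)$ is K\"ahler if and only if it has $\Q$-rank one.
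\end{THM}

The obstruction is a shortage of compact subvarieties in $S$. General linear sections of $S^*$ provide compact subvarieties of $S$ of dimension $c(\Gamma)-1$. Our second result says that one cannot do better outside the special subvarieties. An irreducible closed algebraic subvariety of a Shimura variety is \emph{Hodge generic} if it lies in no proper special subvariety.

\begin{THM}\label{THM:B}
Let $\bG$ be an adjoint, $\Q$-simple, $\Q$-isotropic group whose symmetric space $D$ is Hermitian. Let $\Gamma\subset\bG(\Q)\cap\bG(\R)^+$ be arithmetic, and let $Y\subset S=\Gamma\backslash D$ be Hodge generic. Let $F$ be a proper rational boundary component of $D$, with image $S_F\subset S^*$. If
\[
\dim Y+\dim F\ge \dim S,
\]
then the closures of $Y$ and $S_F$ in $S^*$ meet. Consequently, the maximal dimension of a compact Hodge generic subvariety of $S$ is $c(\Gamma)-1$.
\end{THM}

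For instance, this maximum is $n-2$ for a rational quadratic form of signature $(2,n)$ with $n\geq 5$. It is $p+q-2$ for an isotropic Hermitian form of signature $(p,q)$ over an imaginary quadratic field. It is $rg-1$ for $\Sp(2g)$ over a totally real field of degree $r$, and $16$ for a Hermitian form of $E_7$ of $\Q$-rank three.

\subsection{Context}
Toledo \cite{Toledo} proved that non-uniform lattices are K\"ahler when $D$ is irreducible and is not the disc, the two-dimensional ball, or the Siegel space $\HH_2$ of genus two. He also showed that non-uniform lattices in $\SU(1,1)$ and $\SU(2,1)$ are not K\"ahler. The case of $\Sp(4,\R)$ was left undecided, and it is recorded as open in \cite[\S 3]{LT}. The sufficiency of $c(\Gamma)\ge3$ in Theorem \ref{THM:A} is Toledo's argument. Our contribution is the converse.

Simpson's theorem on rigid local systems \cite{Simpson} has been applied to neighbouring questions. Reznikov \cite{Reznikov} used it to exclude lattices in the universal covering group of $\Sp(4,\R)$ as fundamental groups of projective manifolds. Hain \cite{Hain} used it to prove that mapping class groups of genus three are not K\"ahler, and suggested relating the problem in higher genus to complete subvarieties of $\mathcal M_g$.

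For the moduli space $\cA_g$ of abelian varieties, the last assertion of Theorem \ref{THM:B} is due to Grushevsky, Mondello, Salvati Manni and Tsimerman \cite[Theorem A]{GMST}. They also bound by $g-1$ the dimension of compact Hodge generic subvarieties of indecomposable non-compact special subvarieties of $\cA_g$. Theorem \ref{THM:B} gives the optimal bound in every type, and it also prescribes the cusp which is reached.

\subsection{Strategy of proof}
Theorem \ref{THM:B} is proved in Section \ref{S:cusps}. We follow the method of \cite{GMST}, which builds on \cite{KU}: the Ax--Schanuel theorem forces $Y$ to dominate a non-compact factor of a product. The product we use is a subdomain $T\times F$ attached to the given boundary component, and we move it only within the normalizer of $F$.

Section \ref{S:small} deals with the lattices for which $c(\Gamma)\le2$. Apart from the Fuchsian ones, they are rigid. A compact K\"ahler manifold with such a fundamental group therefore carries a period map, and we show that its image is a curve. This is incompatible with rigidity. The case of Theorem \ref{THM:B} needed here is classical, so Theorem \ref{THM:A} does not depend on the Ax--Schanuel theorem.

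\section{Subvarieties and cusps}\label{S:cusps}

Throughout this section we use the notation of Theorem \ref{THM:B}. Replacing $Y$ by a component of its preimage in a finite covering, we may assume that $\Gamma$ is a neat congruence subgroup. (The hypothesis and the conclusion are both preserved by the finite correspondences which relate commensurable groups.) Let $q:D\to S$ be the projection, and let $\bP\subset\bG$ be the parabolic $\Q$-subgroup normalizing $F$.

\subsection{A product attached to a boundary component}
We recall the structure of $D$ relative to $F$ from \cite[Chapter III, \S\S 3--4]{AMRT}. A Levi $\Q$-subgroup of $\bP$ determines a cocharacter $w:\mathbb G_m\to\bP$, defined over $\Q$, and a grading $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$. The space $\mathfrak g_2$ is the centre of the nilpotent radical of the Lie algebra of $\bP$. In suitable algebraic coordinates, $D$ is a Siegel domain
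\[
D=\{(u,v,f)\in\mathfrak g_{2,\C}\times\C^k\times F\ ;\ \operatorname{Im}u-h_f(v,v)\in C\},
\]
where $C\subset\mathfrak g_{2,\R}$ is an open cone and $h_f$ is real bilinear. The group $\exp\mathfrak g_{2,\R}$ acts by translations on $u$, and $w(s)$ acts by $(u,v,f)\mapsto(s^2u,sv,f)$.

Let $T=\mathfrak g_{2,\R}+iC$, and define $j:T\times F\to D$ by $j(u,f)=(u,0,f)$.

\begin{lemma}\label{L:product}
Let $p\in\bP(\Q)\cap\bP(\R)^+$. There are arithmetic quotients $S_1$ of $T$ and $S_2$ of $F$ such that $p\circ j$ induces a morphism
\[
\varphi:S_1^*\times S_2^*\longrightarrow S^*.
\]
Moreover, there is a point $\infty\in S_1^*$ such that $\varphi(\{\infty\}\times S_2^*)$ lies in the closure of $S_F$.
\end{lemma}

\begin{proof}
The image of $j$ is the fixed locus of the involution $w(-1)\in\bG(\Q)$. It is therefore the symmetric space of the centralizer of $w(-1)$, a reductive $\Q$-group with Lie algebra $\mathfrak g_{-2}\oplus\mathfrak g_0\oplus\mathfrak g_2$. In the identity component of this group, let $\bG_1$ be the normal subgroup generated by $\exp\mathfrak g_2$. Let $\bG_2$ be the product of the other $\Q$-simple factors of the derived group.

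The translations in $u$ act trivially on $F$, hence so does $\bG_1(\R)^+$. Its orbits are products of irreducible factors of $T$, and they are stable under all real translations. So $\bG_1(\R)^+$ is transitive on $T$. It follows that $T$ and $F$ are the symmetric spaces of $\bG_1$ and $\bG_2$.

Let $S_1$ and $S_2$ be their quotients by the arithmetic groups $p^{-1}\Gamma p\cap\bG_i(\R)^+$. Then $p\circ j$ induces a holomorphic map $S_1\times S_2\to S$. By \cite{KK}, such a map between arithmetic quotients extends to the Baily--Borel compactifications.

Fix $a\in C$. As $t\to+\infty$, the ray $ita$ converges to the boundary point of $T$ normalized by $\bP\cap\bG_1$. This point is rational, and we call $\infty$ its image in $S_1^*$. For every $f\in F$, the ray $j(ita,f)=w(\sqrt t)\,j(ia,f)$ converges to $f$ in the Satake topology. Since $p$ preserves $F$, we get $\varphi(\{\infty\}\times S_2)\subset S_F$. The last assertion follows by continuity.
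\end{proof}

\subsection{Intersections of the expected dimension}
We use the following form of the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT}. An algebraic subvariety of $D$ is an irreducible component of the trace on $D$ of an algebraic subvariety of the compact dual.

\begin{thm}\label{T:AS}
Let $A\subset D$ and $Y\subset S$ be irreducible algebraic subvarieties, and let $U$ be an irreducible analytic component of $A\cap q^{-1}(Y)$. If
\[
\dim U>\dim A+\dim Y-\dim D,
\]
then $q(U)$ is contained in a proper weakly special subvariety of $S$.
\end{thm}

Recall that a weakly special subvariety has the form $q(D_1\times\{x_2\})$. Here $D_1\times D_2\subset D$ is the domain of a Shimura subdatum, split according to a decomposition of its adjoint group over $\Q$. As $\bG$ is $\Q$-simple, the equality $D_1\times D_2=D$ forces $D_1$ to be $D$ or a point. Thus every proper weakly special subvariety of positive dimension lies in a proper special subvariety.

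\begin{lemma}\label{L:move}
Suppose that $\dim Y+\dim F\ge\dim D$. Then there are $p\in\bP(\Q)\cap\bP(\R)^+$ and a non-empty open set $\Omega\subset T$ such that $p\,j(\{x\}\times F)$ meets $q^{-1}(Y)$ for every $x\in\Omega$.
\end{lemma}

\begin{proof}
There are countably many special subvarieties. So we can choose a smooth point $y$ of $q^{-1}(Y)$ such that $q(y)$ lies in no proper special subvariety. Since $\bP(\R)^+$ is transitive on $D$, we have
\[
y\in A:=p_0\,j(\{x_0\}\times F)
\]
for some $p_0\in\bP(\R)^+$ and $x_0\in T$. The set $A$ is algebraic.

Put $m=\dim D-\dim F$, so that $\dim Y\ge m$. Consider a component of $A\cap q^{-1}(Y)$ through $y$. If its dimension were larger than $\dim Y-m$, it would be positive. Theorem \ref{T:AS} would then place $q(y)$ in a proper weakly special subvariety of positive dimension, contrary to the choice of $y$. Hence $A\cap q^{-1}(Y)$ has dimension $\dim Y-m$ at $y$. Cutting $q^{-1}(Y)$ with $\dim Y-m$ general hyperplanes through $y$, we find a small closed $m$-dimensional complex ball $B\subset q^{-1}(Y)$, centred at $y$, with $B\cap A=\{y\}$.

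Let $\pi=(u,v):D\to\C^m$. For $p\in\bP(\R)^+$ and $x\in T$, the zeros of the holomorphic map
\[
\psi_{p,x}:B\to\C^m,\qquad z\mapsto\pi(p^{-1}z)-(x,0),
\]
are the points of $B\cap p\,j(\{x\}\times F)$. The map $\psi_{p_0,x_0}$ vanishes only at $y$, so it has positive degree over $0$. This degree is unchanged for $(p,x)$ close to $(p_0,x_0)$, and therefore $\psi_{p,x}$ still has a zero. Finally, $\bP(\Q)$ is dense in $\bP(\R)$ by real approximation, so $p$ can be taken rational.
\end{proof}

\subsection{Synthesis}
We now prove Theorem \ref{THM:B}. Choose $p$ as in Lemma \ref{L:move}, and let $\varphi$ be the morphism given by Lemma \ref{L:product}. Let $Y^*$ be the closure of $Y$ in $S^*$. The projection of $\varphi^{-1}(Y^*)$ to $S_1^*$ is a closed subvariety. It contains the image of $\Omega$, so it is all of $S_1^*$. Hence $\varphi(\infty,b)\in Y^*$ for some $b\in S_2^*$, and this point lies in the closure of $S_F$.

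Taking $F$ of maximal dimension, we see that a Hodge generic subvariety of dimension at least $c(\Gamma)$ is never compact. Conversely, choose a point of $S$ outside all proper special subvarieties. A general linear section of $S^*$ of dimension $c(\Gamma)-1$ through this point misses the boundary. Any of its components through the point is compact and Hodge generic. \qed

\section{Lattices with boundary of codimension at most two}\label{S:small}

\subsection{The exceptional lattices}
We call \emph{exceptional} a torsion-free group of one of the following types.
\begin{enumerate}
\item[(a)] A non-uniform lattice in $\SL(2,\R)$.
\item[(b)] A non-uniform lattice in $\SU(2,1)$.
\item[(c)] An irreducible non-uniform lattice in $\SL(2,\R)\times\SL(2,\R)$.
\item[(d)] A subgroup of finite index in $\Sp(4,\Z)$.
\end{enumerate}

\begin{lemma}\label{L:list}
An irreducible lattice $\Gamma$ with $c(\Gamma)\le2$ has a subgroup of finite index isomorphic to an exceptional lattice. A non-uniform lattice in $\Sp(4,\R)$ has $c(\Gamma)=3$ if its $\Q$-rank is one, and $c(\Gamma)=2$ if its $\Q$-rank is two.
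\end{lemma}

\begin{proof}
Isogenies of the ambient group are harmless, since $\Gamma$ has a torsion-free subgroup of finite index. In real rank one, $D$ is the ball of dimension $n$ and $c(\Gamma)=n$. This gives types (a) and (b).

In higher rank, $\Gamma$ is arithmetic and comes from a $\Q$-simple isotropic group $\bG$. A proper rational boundary component is a product of proper boundary components of all the irreducible factors of $D$. For an irreducible domain of rank $r$ with root multiplicities $a,b$, the largest proper boundary components have codimension
\[
1+a(r-1)+b.
\]
So $c(\Gamma)\le2$ leaves two possibilities. Either $D$ is the bidisc, which gives type (c), or $D$ is irreducible with $(r,a,b)=(2,1,0)$, that is, $D=\HH_2$.

When $D=\HH_2$, the adjoint group of $\bG$ is $\SO(Q)$ for a rational quadratic form $Q$ of signature $(2,3)$. Rational boundary components of dimension $0$ and $1$ correspond to isotropic lines and isotropic planes. If $Q$ has Witt index one, then $c(\Gamma)=3$. If $Q$ has Witt index two, then $c(\Gamma)=2$ and $\bG$ is split, so that $\Gamma$ is commensurable with a conjugate of $\Sp(4,\Z)$.
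\end{proof}

\begin{lemma}\label{L:nosurface}
Let $\Gamma$ be exceptional of type (b), (c) or (d). Let $D$ be its symmetric space, with any invariant complex structure. Then every compact analytic subset of $\Gamma\backslash D$ has dimension at most one.
\end{lemma}

\begin{proof}
In types (b) and (c), the quotient is a connected non-compact surface.

In type (d), the two invariant complex structures are conjugate and have the same analytic subsets. The quotient is finite over $\cA_2$, so it suffices to show that $\cA_2$ contains no compact surface. Igusa's modular form $\chi_{10}$ vanishes exactly on the locus of products of elliptic curves \cite{Igusa}. This locus is a finite image of $\cA_1\times\cA_1=\C^2$, and hence contains no compact curve. On the other hand, a power of $\chi_{10}$ is a section of an ample line bundle. It would vanish along a compact curve on any compact surface.
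\end{proof}

\subsection{Variations of Hodge structure}
Let $X$ be a connected compact K\"ahler manifold. A \emph{polarized complex variation of Hodge structure} on a local system $V$ consists of a flat Hermitian form $h$ and a smooth $h$-orthogonal decomposition $V=\bigoplus V^p$ with the following properties. The form $(-1)^ph$ is positive on $V^p$, and the bundles $\mathcal F^p=\bigoplus_{i\ge p}V^i$ are holomorphic and satisfy $\nabla\mathcal F^p\subset\mathcal F^{p-1}\otimes\Omega^1_X$.

Identifying $V^p$ with $\mathcal F^p/\mathcal F^{p+1}$, the connection induces holomorphic maps
\[
\theta_p:V^p\to V^{p-1}\otimes\Omega^1_X,\qquad \theta_{p-1}\wedge\theta_p=0.
\]
The flag $\mathcal F^\bullet$ defines an equivariant holomorphic period map $\widetilde X\to\cD$, whose differential is $(\theta_p)_p$. Here $\cD$ is the complex manifold of flags with the given ranks and signs, and the unitary group of $h$ acts properly on it.

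We need two standard results: \cite[Lemma 4.5]{Simpson} for the first and \cite[Proposition 1.13]{Deligne} for the second.

\begin{thm}\label{T:Simpson}
Let $V$ be an irreducible complex local system on $X$ with trivial determinant.
\begin{enumerate}
\item If $H^1(\pi_1(X),\mathfrak{sl}(V))=0$, then $V$ underlies a polarized complex variation of Hodge structure.
\item The decomposition $V=\bigoplus V^p$ of such a variation is unique up to a shift of the indices.
\end{enumerate}
\end{thm}

The second part of the next lemma is a familiar consequence of Griffiths transversality.

\begin{lemma}\label{L:types}
Let $V$ be an irreducible local system underlying a polarized complex variation of Hodge structure.
\begin{enumerate}
\item The indices $p$ with $V^p\neq0$ form an interval, and $\theta_p\neq0$ whenever $V^p$ and $V^{p-1}$ are both non-zero.
\item If all the non-zero $V^p$ have rank one, then the period map has rank at most one.
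\item Suppose that $V$ has rank four and monodromy in $\Sp(4,\R)$. Then the ranks of the non-zero $V^p$ are $(2,2)$ or $(1,1,1,1)$. In the first case the two pieces are Lagrangian.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\theta_p=0$, then $\mathcal F^p$ is flat, so it is $0$ or $V$. This proves (1).

In (2), the $\theta_p$ joining consecutive non-zero pieces are, in local frames, non-zero holomorphic $1$-forms with $\theta_{p-1}\wedge\theta_p=0$. On the dense open set where none of them vanishes, they all have the same kernel. So the period map has rank at most one.

For (3), let $\omega$ be the symplectic form. By irreducibility, $h$ is a real multiple of $(x,y)\mapsto i\omega(x,\bar y)$. In particular $h(\bar x,\bar x)=-h(x,x)$. The bundles $\overline{V^{-p}}$ define a second polarized variation on $\overline V=V$. By Theorem \ref{T:Simpson}(2), there is an integer $k$ such that $\overline{V^p}=V^{k-p}$ for all $p$. Conjugation reverses the sign of $h$, so $k$ is odd. The sequence of ranks is thus symmetric and has an even number of non-zero terms, which leaves $(2,2)$ and $(1,1,1,1)$. In the first case each piece is $h$-orthogonal to its conjugate, and this means that it is isotropic for $\omega$.
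\end{proof}

\subsection{Factorization}
The \emph{standard representations} of an exceptional lattice are $\C^3$ in type (b), the two representations $\C^2$ given by the factors in type (c), and $\C^4$ in type (d). A homomorphism $\rho:\pi_1(X)\to\Gamma$ turns them into \emph{standard local systems} on $X$.

\begin{thm}\label{T:factor}
Let $\Gamma$ be exceptional of type (b), (c) or (d), and let $\rho:\pi_1(X)\to\Gamma$ be a homomorphism. Suppose that the standard local systems are irreducible and underlie polarized complex variations of Hodge structure. Then there is a holomorphic surjection $g:X\to C$ with connected fibres, onto a compact Riemann surface of genus at least two, such that $\rho$ factors through $g_*:\pi_1(X)\to\pi_1(C)$.
\end{thm}

\begin{proof}
By irreducibility, each polarization is proportional to the Hermitian form preserved by the ambient group. This form has signature $(2,1)$, $(1,1)$ or $(2,2)$ in types (b), (c) and (d) respectively.

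Let $\cD$ be the period domain. In type (c), we take the product of the two period domains. The group $\Gamma$ is discrete and torsion-free, so it acts freely and properly on $\cD$. We obtain a holomorphic map
\[
f:X\longrightarrow\Gamma\backslash\cD
\]
of complex manifolds, and $\rho$ is the composition of $f_*$ with $\pi_1(\Gamma\backslash\cD)\to\Gamma$.

We claim that the compact analytic set $f(X)$ has dimension at most one. By Lemma \ref{L:types}, the possible ranks of the Hodge bundles are as follows.
\begin{itemize}
\item In type (b): $(2,1)$, $(1,2)$ or $(1,1,1)$.
\item In type (c): $(1,1)$ for each of the two local systems.
\item In type (d): $(2,2)$ or $(1,1,1,1)$.
\end{itemize}
For $(1,1,1)$ and $(1,1,1,1)$, the claim is Lemma \ref{L:types}(2). In the other cases of types (b) and (c), $\cD$ is the symmetric space $D$ with an invariant complex structure. For $(2,2)$, Lemma \ref{L:types}(3) shows that the period map takes values in the space of definite Lagrangian planes of a given sign, which is $\HH_2$ or its conjugate. In all these cases the claim follows from Lemma \ref{L:nosurface}.

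The map $f$ is not constant, because $\rho$ is not trivial. Its Stein factorization $X\xrightarrow{\,g\,}C\to\Gamma\backslash\cD$ therefore passes through a normal compact curve $C$, and $\rho$ factors through $g_*$. The image of $\rho$ is not abelian, since it has an irreducible representation of dimension at least two. So $C$ has genus at least two.
\end{proof}

\begin{cor}\label{C:nonrigid}
Let $\Lambda$ be a K\"ahler group and $\rho:\Lambda\to\Gamma$ a homomorphism to an exceptional lattice of type (b), (c) or (d). Suppose that the standard representations are irreducible under $\Lambda$. Then $H^1(\Lambda,\mathfrak{sl}(V))\neq0$ for at least one standard representation $V$.
\end{cor}

\begin{proof}
Write $\Lambda=\pi_1(X)$ and suppose that all these groups vanish. By Theorems \ref{T:Simpson} and \ref{T:factor}, $\rho$ factors through $g_*:\Lambda\to\pi_1(C)$ with $C$ of genus $\gamma\ge2$. Since $g$ has connected fibres, $g_*$ is surjective. So $H^1(\pi_1(C),\mathfrak{sl}(V))$ injects into $H^1(\Lambda,\mathfrak{sl}(V))$. The Euler characteristic formula shows that the first space has dimension at least $(2\gamma-2)\dim\mathfrak{sl}(V)>0$, a contradiction.
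\end{proof}

\subsection{Direct factors}
The result below also covers reducible lattices. In type (a) it is well known, and we include the argument for completeness.

\begin{prop}\label{P:factor}
An exceptional lattice is not a direct factor of any K\"ahler group.
\end{prop}

\begin{proof}
Suppose that $\Lambda=\Gamma\times\Gamma'=\pi_1(X)$, with $\Gamma$ exceptional and $X$ compact K\"ahler.

Assume first that $\Gamma$ has type (b), (c) or (d), and let $V$ be a standard representation. It is irreducible by the Borel density theorem, so $\mathfrak{sl}(V)^\Gamma=0$. We also have $H^1(\Gamma,\mathfrak{sl}(V))=0$. In types (c) and (d), this is Margulis' vanishing of $H^1$ with finite-dimensional coefficients for irreducible lattices of higher rank \cite[Chapter IX, \S 6]{Margulis}. In type (b), $\mathfrak{sl}(V)$ is the complexified adjoint representation of $\SU(2,1)$, and the vanishing is the infinitesimal rigidity theorem of Garland and Raghunathan \cite{GR}. Letting $\Lambda$ act through its projection to $\Gamma$, we find
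\[
H^1(\Lambda,\mathfrak{sl}(V))=H^1(\Gamma,\mathfrak{sl}(V))\oplus\Hom\big(\Gamma',\mathfrak{sl}(V)^\Gamma\big)=0.
\]
This contradicts Corollary \ref{C:nonrigid}.

In type (a), $\Gamma$ is free of rank at least two. So $U=H^1(\Gamma,\C)\subset H^1(X,\C)$ has dimension at least two, and the cup product vanishes on it. By Catanese's isotropic subspace theorem \cite{Catanese}, there is a fibration $g:X\to C$ onto a curve of genus at least two with $U\subset g^*H^1(C,\C)$.

The groups $g_*\Gamma$ and $g_*\Gamma'$ are commuting normal subgroups of $\pi_1(C)$, so one of them is trivial. The non-zero classes in $U$ do not vanish on $\Gamma$, hence $g_*\Gamma'=1$. It follows that $g^*H^1(C,\C)\subset U$. But the cup product on $H^1(C,\C)$ is non-zero, and $g^*$ is injective on $H^2$ because $X$ is K\"ahler. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{THM:A}}

The lattice $\Gamma$ has a normal subgroup of finite index
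\[
\Gamma_0=\Gamma_1\times\dots\times\Gamma_r,
\]
where each $\Gamma_i$ is a torsion-free irreducible lattice in a normal subgroup of $G$ and is normalized by $\Gamma$. The minimal compactification $S_0^*$ of $S_0=\Gamma_0\backslash D$ is the product of those of the factors. Hence $c(\Gamma)=\min_i c(\Gamma_i)$.

Suppose that $c(\Gamma)\le2$. By Lemma \ref{L:list}, some subgroup of finite index in $\Gamma$ has an exceptional lattice as a direct factor. This subgroup is not K\"ahler, by Proposition \ref{P:factor}. Subgroups of finite index in K\"ahler groups are K\"ahler, so $\Gamma$ is not K\"ahler either.

Suppose now that $c(\Gamma)\ge3$. We argue as in \cite{Toledo}. The finite group $\Phi=\Gamma/\Gamma_0$ acts on $S_0^*$. By \cite{Serre}, it acts freely on some simply connected projective surface $Z$. The variety
\[
N=(S_0\times Z)/\Phi=\Gamma\backslash(D\times Z)
\]
is smooth, of dimension at least three, and has fundamental group $\Gamma$. Its complement in the projective variety $N^*=(S_0^*\times Z)/\Phi$ has codimension at least three. A general linear section $\Sigma$ of $N^*$ of dimension two is therefore a smooth projective surface contained in $N$. The Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S 5.1]{GM} gives $\pi_1(\Sigma)\simeq\pi_1(N)=\Gamma$.

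The assertions about $\Sp(4,\Z)$ and $\Sp(4,\R)$ now follow from Lemma \ref{L:list}. \qed

\end{document}
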